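\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\dc}{{\rm d^c}}
\renewcommand{\d}{{\rm d}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Per}{{\rm Per}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cP}{{\cal P}}
\newcommand{\E}{{\cal E}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{examples}[theorem]{Examples}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof.}}{\par\hfill$\square$\end{trivlist}}
\numberwithin{equation}{section}
\title{Hyperbolic periodic orbits of holomorphic correspondences on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
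\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a holomorphic correspondence with finite projections on a compact K\"ahler manifold. Assume that no two consecutive dynamical degrees of $F$ are maximal. We prove that almost all isolated periodic orbits are hyperbolic, that those with $p$ expanding multipliers are counted by the trace of $F^n$ on $H^{p,p}$, and that they are equidistributed. In particular, this settles for such correspondences the problem of Dinh and Sibony on periodic points when the action on cohomology is simple.
\end{abstract}
\noindent{\it Key words:} Correspondence, Dynamical degree, Saddle periodic point, Equidistribution, Lefschetz formula

\section{Introduction}

A {\it periodic orbit of period $n$} of a multivalued map $F$ is a sequence $x_0,\ldots,x_n=x_0$ in which each point is an image of the preceding one. When $F$ is a holomorphic correspondence on a compact K\"ahler manifold $X$ of dimension $k$, the Lefschetz formula suggests that the number of these orbits is governed by the dynamical degrees $d_0,\ldots,d_k$. It does not prove this, because periodic orbits may form families of positive dimension. It also says nothing about their multiplicities, their positions or their multipliers.

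When the topological degree $d_k$ dominates, one expects repelling orbits. Their equidistribution is due to Lyubich \cite{Ly} on $\P^1$, to Briend--Duval \cite{BD} on $\P^k$ and to Dinh--Nguyen--Truong \cite{DNT} for meromorphic maps. Dinh treated polynomial correspondences of Lojasiewicz exponent greater than one \cite{D1}, and gave a criterion for correspondences of Riemann surfaces \cite{D2}. For Riemann surfaces with $d_0=d_1$, see \cite{Bal}.

When an intermediate degree dominates, one expects saddles. The known results concern maps: H\'enon maps (Bedford--Lyubich--Smillie \cite{BLS}, Dinh--Sibony \cite{DS1}), automorphisms and birational maps of projective surfaces (Cantat \cite{Ca}, Dujardin \cite{Du}), and recently automorphisms of K\"ahler manifolds with simple action on cohomology (Luo--Zhou \cite{LZ}). On counting periodic points of maps, see also \cite{DNV,Li}.

In their survey of open problems \cite{DS2}, Dinh and Sibony propose to extend the equidistribution of periodic points to holomorphic correspondences with simple action on cohomology. In this setting, Dinh--Nguyen--Vu \cite{DNV} proved the convergence of the normalized graphs of $F^n$, and Vu \cite{Vu} gave upper bounds for the number of isolated periodic points. Luo and Vergamini constructed the Green currents \cite{LV1} and showed that they are woven on projective surfaces \cite{LV2}. To our knowledge, the equidistribution problem has remained open for correspondences with a dominant intermediate degree, even on surfaces.

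We solve it here under a weaker hypothesis. Let $d$ be the largest dynamical degree, and assume only that {\it no two consecutive degrees are equal to $d$}. If $d_p=d$, we show that the number of hyperbolic orbits of period $n$ with $p$ expanding multipliers is
$$\Tr\big((F^n)^*\,|\,H^{p,p}(X)\big)+O(d^ne^{-n^\tau/2})$$
for some $\tau>0$, and that these orbits equidistribute at the same speed. All the other isolated orbits, counted with multiplicity, fit in the error term (Theorem~\ref{main}).

For a map, log-concavity of the degrees reduces our hypothesis to the existence of one dominant degree. Correspondences behave differently. Several degrees may be maximal, and then orbits of different indices coexist in comparable numbers. Jordan blocks occur, and then the volume of the graph of $F^n$ is much larger than the number of periodic orbits, so the limit of the normalized graphs does not determine the count. Finally, a branch of $F$ may have zero or infinite derivative. Our proof uses neither Pesin theory nor laminarity. For endomorphisms of $\P^k$, a smaller error than ours is known \cite{dTDK}.

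In Section 2 we estimate intersection numbers on spaces of orbits, in the manner of Gromov \cite{Gr}. We then study the limit measures by testing them on quasi-p.s.h.\ functions and bounding the mass of their $\ddc$, a method used for polynomial correspondences in \cite{D1}. In Section 3 we allow an orbit to jump, and show that a jump has almost no influence on distant parts of the orbit. In Section 4 we deduce that long orbits are hyperbolic with overwhelming probability. The exponent obtained is the one found by De Th\'elin \cite{dT} for the Lyapunov exponents of maps.

The main theorem is proved in Section 5. We consider cyclic orbits with {\it two} tiny jumps in opposite positions. Each part of such a cycle is far from one of the jumps, so it looks like a part of an ordinary long orbit. Hence almost all these cycles are hyperbolic and can be closed up. Section 6 gives applications to algebraic recurrences and to words in automorphisms.

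Throughout, $\ddc=\frac i\pi\partial\bar\partial$, and positivity of forms is strong positivity. We write $|\Phi|\le\Psi$ if $\Psi\pm\Phi\ge0$. A function $v$ is {\it $\Theta$-p.s.h.} if it is quasi-p.s.h.\ and $\ddc v\ge-\Theta$. The letter $C$ denotes constants independent of the lengths of the orbits and of the size of the jumps, and $\asymp$ means equality up to such a factor. Integrals over singular spaces are computed on a desingularization.

\section{Holomorphic correspondences}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k\ge1$. A {\it holomorphic correspondence} $F$ is given by its graph, a finite sum $\sum\Gamma_j$ of irreducible $k$-dimensional analytic subsets of $X\times X$, repetitions allowed. We always assume that {\it both} projections are finite on each $\Gamma_j$. In the terminology of \cite{LV1}, both $F$ and $F^{-1}$ are holomorphic.

Let $Y_1$ be the disjoint union of the normalizations of the $\Gamma_j$, with its projections $x_0,x_1:Y_1\to X$. An {\it orbit of length $n$} is a sequence $(y_1,\ldots,y_n)\in Y_1^n$ with $x_1(y_i)=x_0(y_{i+1})$. It visits points $x_0,\ldots,x_n$ of $X$. The maps $x_i$ are finite and open on the set of orbits. So this set has pure dimension $k$, and each $x_i$ maps each of its components onto $X$. Let $Y_n$ be its normalization, and $Y_0:=X$. We write $Y_I$ when time runs over another interval $I$ of integers. Put
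$$\omega_i:=x_i^*\omega,\qquad \nu_n^q:=\omega_0^{k-q}\wedge\omega_n^q .$$
The $\nu_n^q$ are positive measures on $Y_n$, and $\nu^q_I$ is defined in the same way.

Fix a proper analytic set $D\subset X$ over whose complement both projections of $Y_1$ are unramified coverings. An orbit is {\it regular} if it avoids $D$. At such an orbit, all the $x_i$ are local biholomorphisms.

The operator $F^*:=(x_0)_*x_1^*$ acts on cohomology. The {\it dynamical degree} $d_q$ is its spectral radius on $H^{q,q}(X,\R)$. The inverse correspondence has degrees $d_{k-q}$. Put $d:=\max d_q$ and $\cP:=\{q:\ d_q=d\}$. Our standing hypothesis is
\begin{center}
(H)\qquad $\cP$ does not contain two consecutive integers.
\end{center}
Put $\delta:=\max_{q\notin\cP}d_q$ and $\rho:=\delta/d$, so that $0<\rho<1$. Hypothesis (H) also holds for $F^{-1}$, so every statement below has a time-reversed version.

Let $\xi_c$ be the harmonic form in a class $c$. Fix $p\in\cP$ and let $P$ be the operator $d^{-1}F^*$ on $H^{p,p}(X,\R)$. Let $Z_p$ be the set of its eigenvalues of modulus 1, let $\Pi_\zeta$ be their spectral projectors, and put $\Pi:=\sum\Pi_\zeta$. For a smooth function $\varphi$, define an endomorphism $M_m(\varphi)$ of $H^{p,p}(X,\R)$ by
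$$c'\smile M_m(\varphi)c:=d^{-m}\int_{Y_{[-i,j]}}\varphi(x_0)\,x_{-i}^*\xi_{c'}\wedge x_j^*\xi_c,\qquad i=\lfloor m/2\rfloor,\ j=\lceil m/2\rceil .$$

\begin{proposition}\label{trace}
There are a number $\theta<1$ and an endomorphism $M(\varphi)=M(\varphi)\Pi$, linear in $\varphi$, such that for $a=\lfloor n/2\rfloor$
$$\Tr\big(M_a(\varphi)P^{n-a}\big)=\Tr\big(M(\varphi)P^n\big)+O(\theta^n\|\varphi\|_{{\cal C}^2}).$$
If $\varphi$ is $\omega$-p.s.h., then $\|M(\varphi)\|\le C(1+\|\varphi\|_{L^1})$. If $Z_p=\{1\}$ and $\Pi$ has rank one, then $M_m(\varphi)\to\Tr(M(\varphi))\,\Pi$.
\end{proposition}

The idea is to shorten the orbits one step at a time. The next lemma measures the cost of one step. It is a form of the boundedness of the super-potentials of $F^*\xi_c$ (compare \cite{DNV}). Here $F^*\xi_c$ is the sum of the pull-backs of $\xi_c$ by the branches of $F$, a smooth form outside $D$.

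\begin{lemma}\label{step}
Let $Z$ be a compact complex manifold, and let $x:Z\to X$ be holomorphic and surjective on each component. Let $\Theta$ and $\Psi$ be smooth closed positive forms on $Z$, of bidegree $(1,1)$ and of bidimension $(q,q)$ respectively. For every $\Theta$-p.s.h.\ function $v$ and every $c\in H^{q,q}(X,\R)$,
$$\Big|\int_Zv\,\Psi\wedge x^*(F^*\xi_c-\xi_{F^*c})\Big|\le C\|c\|\int_Z\Theta\wedge\Psi\wedge x^*\omega^{q-1},$$
where $C$ depends only on $F$ and $\omega$. For $q=0$ the left side is zero.
\end{lemma}
\begin{proof}
Put $m:=d_0$. The multiset $F(x)$ depends continuously on $x$, as a point of $X^m/\mathfrak S_m$. The orderings of the $m$ branches form a covering of $X\setminus D$. Take a component of it, and desingularize the closure of its image in $X^{m+1}$. We get a compact K\"ahler manifold $(G,\omega_G)$ of dimension $k$ and surjective maps $\pi,f_1,\ldots,f_m:G\to X$ such that $F\circ\pi=\{f_1,\ldots,f_m\}$.

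An invariant real cohomology class on $X^m$ comes from $X^m/\mathfrak S_m$. Hence $\sum f_j^*c=\pi^*c'$ for some class $c'$, and applying $\pi_*$ gives $c'=F^*c$. By the $\ddc$-lemma,
$$\sum f_j^*\xi_c-\pi^*\xi_{F^*c}=\ddc U\quad\mbox{with}\quad|U|\le C\|c\|\,\omega_G^{q-1}.$$
Let $Z'$ be a desingularization of the part of $Z\times_XG$ which dominates $X$. It has degree $\deg\pi$ over $Z$. The current $\ddc v$ is a difference of two positive closed currents in the class of $\Theta$. Integrating by parts on $Z'$, we bound the left side of the lemma by $C\|c\|\int_{Z'}\Theta\wedge\Psi\wedge\omega_G^{q-1}$.

Finally, $\pi^*\pi_*\omega_G\ge\omega_G$. So $C\pi^*\omega-\omega_G$ is cohomologous to a positive closed $(1,1)$-current, which can be pulled back to $Z'$. We may therefore replace the factors $\omega_G$ by $C\pi^*\omega$, one after the other.
\end{proof}

Consider a product $\omega_{i_1}\wedge\cdots\wedge\omega_{i_k}$ on $Y_N$. We say that the step from $l$ to $l+1$ has {\it degree} $q$ if exactly $q$ of the indices are greater than $l$.

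\begin{lemma}\label{mixed}
If at least $b$ steps have their degree outside $\cP$, then
$$\int_{Y_N}\omega_{i_1}\wedge\cdots\wedge\omega_{i_k}\le C(N+1)^C\rho^b\,d^N.$$
\end{lemma}
\begin{proof}
Order the indices increasingly. Integrating out the last step of an orbit replaces $x_{l+1}^*\xi$ by $x_l^*F^*\xi$. By Lemma~\ref{step} with $v=1$ and $\Theta=0$, only the class of $F^*\xi$ matters. So the integral equals
$$\int_X(F^*)^{i_1}\Big(\{\omega\}\smile(F^*)^{i_2-i_1}\big(\cdots\{\omega\}\smile(F^*)^{N-i_k}1\big)\Big).$$
The norm of $(F^*)^l$ on $H^{q,q}$ is at most $C(l+1)^Cd_q^l$, and the lemma follows.
\end{proof}

\noindent{\bf End of the proof of Proposition \ref{trace}.}
By linearity we may assume that $\varphi$ is $\omega$-p.s.h. Write $\xi_{c'}$ as a difference of closed positive forms, and apply Lemma~\ref{step} to the last step of the orbit. The error is bounded by the integral of $\omega_{-i}^{k-p}\wedge\omega_0\wedge\omega_j^{p-1}$, in which $j$ steps have degree $p-1\notin\cP$. The first step is treated in the same way. So, according to the parity of $m$,
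$$M_{m+1}=M_mP+E_m\quad\mbox{or}\quad M_{m+1}=PM_m+E_m,\qquad\|E_m\|\le C(m+1)^C\rho^{m/2}.$$
It follows that $\Tr(M_aP^{n-a})=\Tr(M_0P^n)+\sum_{m<a}\Tr(E_mP^{n-m-1})$. The powers of $P({\rm id}-\Pi)$ decay exponentially. On the range of $\Pi$, the positive and negative powers of $P$ grow polynomially. So we can take
$$M(\varphi):=M_0\Pi+\sum_{m\ge0}E_mP^{-m-1}\Pi .$$
The second assertion holds because $\|M_0\|\le C\|\varphi\|_{L^1}$. In the last case $P^m\to\Pi$, so the recursion gives $M_m\to\Pi(M_0+\sum E_l)\Pi=\Tr(M(\varphi))\Pi$.
\hfill$\square$

\section{Broken orbits}

From now on $n$ is large, and all orbits have length $N\le n$. A small number $\tau\in(0,1/4)$ will be chosen in Section 4. Put
$$L:=\lfloor n^{2\tau}\rfloor,\qquad S:=\exp(n^\tau),\qquad s:=S^2,\qquad\eps:=e^{-s}.$$
We denote by $\E_N$ any quantity which is $O(n^Cd^N/S)$, and call it {\it negligible}. Note that $n^CS^3\rho^Ld^N$ is negligible, and that $e^{CS}\eps^{1/4}\to0$ for every $C$.

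Fix an $\omega$-p.s.h.\ function $w\le-1$ such that $e^{C_0w}$ is smooth, for some $C_0>0$, and vanishes exactly on $D$. It is obtained by patching local generators of the ideal of $D$, see \cite[Lemma 2.1]{DP}. For a set $I$ of times, put
$$\Sigma_I:=\sum_{i\in I}|w(x_i)|,\qquad\Theta_I:=\sum_{i\in I}\omega_i .$$
By Cauchy's estimates, each branch of $F^{\pm1}$ at $x\notin D$ is defined on a ball of radius $e^{Cw(x)}$, where its first two derivatives are bounded by $e^{-Cw(x)}$. For an interval $I$, this gives
\begin{equation}\label{dist}
\omega_j\le e^{C\Sigma_I}\omega_i\quad\mbox{for }i,j\in I,
\end{equation}
and also the following property.
\begin{itemize}
\item[(L)] At an orbit with $\Sigma_I\le5S$, the maps $x_j\circ x_i^{-1}$, for $i,j\in I$, are defined on balls of radius $e^{-CS}$. On these balls their first two derivatives are bounded by $e^{CS}$, and each $\Sigma_J$ with $J\subset I$ varies by less than 1.
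\end{itemize}

A function on the set of regular orbits in $Y_I$ is {\it tame on $I$} if it equals $v-v'$, where $v,v'$ are continuous, $n^C\Theta_I$-p.s.h.\ and bounded in modulus by $n^C\Sigma_I$. For example, $\Sigma_I$ is tame. The maximum or minimum of polynomially many tame functions is tame, because
\begin{equation}\label{max}
\max_j\,(v_j-v_j')=\max_j\Big(v_j+\sum_{l\ne j}v_l'\Big)-\sum_lv_l' .
\end{equation}

\begin{proposition}\label{dec}
Let $L\le a\le N-L$ and $0\le\theta\le n$, and let $f$ be tame on $[0,a-L]$. Then, with $C$ independent of $\tau$,
$$\nu_N^p\{f\ge0,\ \Sigma_{[a+L,N]}\ge\theta\}\le C\,\nu_a^p\{f\ge-1\}\ \nu^p_{N-a}\{\Sigma_{[0,N-a]}\ge\theta-2\}+\E_N .$$
\end{proposition}

To prove this, we break the orbit at time $a$ with a jump of size $\eps$, and then let the jump become arbitrary. The lemmas needed for this will be used again in Section 5.

We first describe the jumps. On $X\times X$, with coordinates $(x,x')$ and diagonal $\Delta$, put $\Omega:=\omega(x)+\omega(x')$. In a chart, put $t:=x'-x$. Fix a smooth function $0\le h\le1/2$ which is positive outside $\Delta$ and which, near $\Delta$, is a small multiple of a convex combination of the functions $|t|^2$, glued by a partition of unity. Put
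$$u_\eps:=\tfrac12\log(h+\eps^2),\qquad\beta:=A\Omega+\ddc u_\eps ,$$
where $A$ is a large constant. Then $-s\le u_\eps\le0$. Let $\alpha$ be the harmonic form in the class of $\Delta$. Part (c) of the next lemma is a truncation of a Green form of logarithmic type \cite{BGS}.

\begin{lemma}\label{ker}
{\rm(a)} We have $\beta\asymp\Omega+\ddc\log(|t|^2+\eps^2)$ near $\Delta$, and $\beta\asymp\Omega$ elsewhere. In particular $\beta\asymp\Omega+\eps^{-2}\ddc|t|^2$ on $\{h<100\eps^2\}$.

{\rm(b)} For $m\ge1$, we have $\beta^m=(A\Omega)^m+\ddc V_m$ with $-Cs\beta^{m-1}\le V_m\le0$.

{\rm(c)} There is a smooth form $\alpha_\eps=\alpha+\ddc V$, with compact support in $\{h<\eps^2\}$, such that $|\alpha_\eps|\le C\beta^k$ and $|V|\le Cs\beta^{k-1}$.
\end{lemma}
\begin{proof}
Blow up $\Delta$, let $E$ be the exceptional divisor, and put $u:=\frac12\log h$. Locally $u-\log|t|$ is smooth on the blow-up. So $\ddc u=[E]+\varpi$, where $\varpi$ is smooth and is positive on the fibres of $E\to\Delta$. For $A$ large, $\hat\beta:=A\Omega+\varpi$ is a K\"ahler form, locally comparable to $\Omega+\ddc\log|t|$ outside $E$. With $\vartheta:=h/(h+\eps^2)$ we have
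$$\beta=(1-\vartheta)A\Omega+\vartheta\hat\beta+2\vartheta(1-\vartheta)\,\d u\wedge\dc u .$$
Comparing with the same computation for $|t|^2$ in place of $h$ gives (a). For (b), take $V_m:=u_\eps\sum_j\beta^j\wedge(A\Omega)^{m-1-j}$.

The pull-back of $\{\alpha\}$ vanishes outside $E$, so it is the Gysin image of a class on $E$. The ring $H^*(E)$ is generated by $H^*(\Delta)$ and $\{E\}|_E$, so this class extends to the blow-up. Hence $\{\alpha\}=\{E\}\smile\{\eta\}$ for a smooth closed real $(k-1,k-1)$-form $\eta$ on the blow-up. By the $\ddc$-lemma, $\alpha+\varpi\wedge\eta=-\ddc\gamma$ with $\gamma$ smooth there. Take a smooth function $\kappa$ equal to 0 on $(-\infty,-2]$ and to 1 on $[-1,\infty)$, and put
$$V:=\kappa(u+s)\,\big((u+s)\eta+\gamma\big).$$
Then $\alpha+\ddc V=0$ where $u+s\ge-1$. On the support of $V$ we have $\hat\beta\le C\beta$. Where $-2\le u+s\le-1$, we also have $\d u\wedge\dc u\le C\beta$. This gives (c).
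\end{proof}

The space of {\it broken orbits} is $W:=Y_{[0,a]}\times Y_{[a,N]}$. We write $x_i'$ and $\omega_i'$ on the second factor. The sums $\Sigma_I$ and $\Theta_I$ include the terms from both factors. There are two {\it junctions}, $(x_a,x_a')$ and $(x_N',x_0)$. A subscript 1 or 2 denotes the pull-back of an object from $X\times X$ by the first or the second junction. Exchanging the factors exchanges the junctions. Distances between times are measured in $\Z/N\Z$.

Since $\beta$ is cohomologous to $A\Omega$, Lemma~\ref{mixed} bounds the integral of any product of $2k$ forms $\omega_i,\omega_i',\beta_1,\beta_2$ by $C(N+1)^Cd^N$. Hypothesis (H) gives more.

\begin{lemma}\label{rule}
Let $L\le a\le N-L$. Consider a product of $2k$ forms $\omega_i,\omega_i'$. Assume that $k+1$ or $k-1$ of them sit at one junction, and that the others are at distance at least $L$ from it. Then the integral of the product is at most $Cn^C\rho^Ld^N$.
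\end{lemma}
\begin{proof}
We may assume that each factor of $W$ carries $k$ forms. If $q$ forms sit at the end of the piece arriving at the junction, its last $L$ steps have degree $q$. The first $L$ steps of the other piece have degree $k-(k\pm1-q)=q\mp1$. One of these two degrees is not in $\cP$.
\end{proof}

\begin{lemma}\label{int}
For $0\le i,a\le N$ and $1\le m\le k$, the integrals
$$\int_{Y_N}|w(x_i)|\,\nu_N^q,\qquad\int_W\Sigma_{\{i\}}\,\beta_1^k\wedge\Omega_2^k,\qquad\int_W|u_{\eps,1}|\,\beta_1^{k-m}\wedge\Omega_2^{k+m}$$
are at most $C(N+1)^Cd^N$.
\end{lemma}
\begin{proof}
Each integral is a sum of terms $\int|v|\,\Psi\wedge\omega_N^q$, where $v\le0$ is $C\omega_i$-p.s.h., $C\omega_i'$-p.s.h.\ or $A\Omega_1$-p.s.h. Suppose that $v$ and $\Psi$ only involve times up to $j$, where $j$ lies in the last piece. Apply Lemma~\ref{step} $N-j$ times, and bound the errors by Lemma~\ref{mixed}. Since $|\xi_c|\le C\|c\|\omega^q$, we get
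$$\int|v|\,\Psi\wedge\omega_N^q\le C(N-j+1)^Cd^{N-j}\int|v|\,\Psi\wedge\omega_j^q+C(N+1)^Cd^N,$$
where the second integral is over orbits stopped at time $j$. The same holds at the other end.

Shortening both ends reduces the first integral to $\int_X|w|\,\omega^k$. It reduces the third to $\int_{X\times X}|u_\eps|\,\beta^{k-m}\wedge\Omega^{k+m}$, which is bounded because $\|\beta^{k-m}\|\le C\,\dist(x,x')^{2m-2k}$. For the second, shorten to length zero the piece which does not carry $w$. By Lemma~\ref{ker}(a), the integral of $\|\beta^k\|$ in either variable is uniformly bounded. So integrating over that piece leads back to the first integral.
\end{proof}

The next lemma allows us to {\it open} a junction. We state it for the first one.

\begin{lemma}\label{open}
Let $L\le a\le N-L$, and let $I$ be at distance at least $L$ from $a$. Let $g$ be a difference of two continuous $n^CS(\Theta_I+\beta_2)$-p.s.h.\ functions on $W$. Let $\Xi$ be a smooth closed $(k,k)$-form on $X\times X$ with $|\Xi|\le C\beta^k$. Then
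$$\int g\,\big(\beta_1^k-(A\Omega_1)^k\big)\wedge\Xi_2=\E_N,\qquad\int g\,(\alpha_{\eps,1}-\alpha_1)\wedge\Xi_2=\E_N .$$
\end{lemma}
\begin{proof}
By Lemma~\ref{ker} and Stokes' formula, both integrals are bounded by $Cn^CSs\int(\Theta_I+\beta_2)\wedge\beta_1^{k-1}\wedge\beta_2^k$. Replace $\beta$ by $A\Omega$ and apply Lemma~\ref{rule}.
\end{proof}

To apply this to sets, we need cut-off functions.

\begin{lemma}\label{cut}
Let $\psi$ be a continuous $\Theta$-p.s.h.\ function with values in $[-\infty,0]$, where $\Theta\ge0$. On $\{\psi>-2\}$, let $f=v-v'$, where $v,v'$ are continuous, $B\Theta$-p.s.h.\ and bounded in modulus by $B\ge1$. Then there is a function $0\le g\le1$, a difference of two global continuous $CB\Theta$-p.s.h.\ functions, which equals $1$ on $\{\psi\ge-1,\,f\ge0\}$ and vanishes outside $\{\psi>-2,\,f>-1\}$.
\end{lemma}
\begin{proof}
For $j=0,1$ put $g_j:=\max\big(v+j+4B\psi,\ v'+4B\max(\psi,-1)\big)$. Then $|g_j|\le5B$. The difference $g_1-g_0$ has the required values, and it vanishes where $\psi\le-7/4$. Replace $g_j$ by $\max\big(g_j+48B(\psi+7/4),-5B\big)$. This does not change the difference, and the new functions extend by the constant $-5B$.
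\end{proof}

Finally we {\it close} a junction. Let $I$ be an interval containing $a$. On the open set $\{\Sigma_I<5S,\ h_1<100\eps^2\}$ of $W$, property (L) defines a holomorphic map $\sigma$ to $Y_I$. It keeps the first piece, and replaces the second by the orbit which starts at $x_a$ and follows the same branches. Put $\tilde\nu^q:=\beta_1^k\wedge\omega_0^{k-q}\wedge(\omega_N')^q$.

\begin{lemma}\label{close}
We have $\sigma^*\Theta_I\le C(\Theta_I+n\beta_1)$. If $I=[0,N]$ and $E\subset Y_N$ is a Borel set, then $\tilde\nu^q(\sigma^{-1}E)\le C\nu_N^q(E)$. If moreover $\Sigma_I\le S$ on $E$, then $\nu_N^q(E)\le C\tilde\nu^q(\sigma^{-1}E)$.
\end{lemma}
\begin{proof}
Use the local coordinates $x=x_a$ and $t=x_a'-x_a=O(\eps)$. The forms $\sigma^*\omega_i$ and $\omega_i'$ are the pull-backs of one form by $x$ and by $x+t$. By (L),
$$\sigma^*\omega_i\le2\omega_i'+e^{CS}\ddc|t|^2,\qquad\omega_i'\le2\sigma^*\omega_i+e^{CS}\ddc|t|^2 .$$
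Together with Lemma~\ref{ker}(a), this gives the first assertion and
$$\tilde\nu^q\asymp\eps^{-2k}(\ddc|t|^2)^k\wedge\sigma^*\nu_N^q .$$
Indeed, by (\ref{dist}) the other terms of the expansion are smaller by a factor $e^{CS}\eps^2$. The map $(\sigma,x_a')$ is injective. Over an orbit with $\Sigma_I\le S$, its image contains all the $x'$ with $h(x_a,x')<\eps^2$. It remains to integrate in $t$.
\end{proof}

\noindent{\bf End of the proof of Proposition \ref{dec}.}
By Lemma~\ref{int} we may discard the set $\{\Sigma_{[0,N]}>S\}$. On $W$, put
$$J:=[0,a-L]\cup[a+L,N],\qquad\psi:=-\frac{\Sigma_J}{2S},\qquad\tilde f:=\min\big(f,\ \Sigma_{[a+L,N]}-\theta+1\big).$$
By Lemma~\ref{close} and (L), the measure to be estimated is at most $C\tilde\nu^p\{\psi\ge-1,\ \tilde f\ge0\}$. Let $g$ be the function given by Lemma~\ref{cut}. By Lemma~\ref{open},
$$\int g\,\tilde\nu^p=A^k\int g\,\Omega_1^k\wedge\omega_0^{k-p}\wedge(\omega_N')^p+\E_N=A^k\binom kp\int g\ \nu^p_{[0,a]}\otimes\nu^p_{[a,N]}+\E_N .$$
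The result follows, since $g$ vanishes where $\tilde f\le-1$.
\hfill$\square$

\section{Hyperbolicity of long orbits}

Along a regular orbit, the $\omega_i$ are Hermitian metrics on a single $k$-dimensional tangent space. The following definitions make sense for any such sequence of metrics. Put $\ell:=\lfloor n/40\rfloor$ and $\ell':=\ell+2L^2$. A {\it window} at time $j$ is a pair $(b,b')$ with $\ell\le b,b'\le4\ell$. To it we attach
$$\omega^-:=\sum_{i=j-b}^{j-\ell}\omega_i,\qquad\omega^+:=\sum_{i=j+\ell}^{j+b'}\omega_i,$$
and the ratios
$$K^p:=\frac{\sum_{q=p\pm1}(\omega^-)^{k-q}\wedge(\omega^+)^q}{(\omega^-)^{k-p}\wedge(\omega^+)^p},\qquad R^p:=K^p+\frac{\omega_j\wedge(\omega^-+\omega^+)^{k-1}}{(\omega^-)^{k-p}\wedge(\omega^+)^p}.$$
Terms with $q\notin[0,k]$ are omitted. Define
$$r_j^p:=\max_{m\in\{\ell,3\ell\}}\ \ \min_{m\le b,b'\le m+2L^2}\log R^p .$$
The minimum is there because a given window can be spoiled by an orbit which passes very close to $D$ near one of its ends.

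These functions are tame. Indeed, up to a constant factor, the ratio $\omega_{i_1}\wedge\cdots\wedge\omega_{i_k}/\omega_j^k$ is the squared norm of the holomorphic section $\d x_{i_1}\wedge\cdots\wedge\d x_{i_k}/\det\d x_j$ of $x_j^*K_X\otimes\bigotimes_lx_{i_l}^*TX$. The curvature of this bundle is bounded by $C\Theta_I$, where $I$ is the interval covered by the window. So the logarithm of a sum of such ratios is $C\Theta_I$-p.s.h. Its modulus is at most $C\Sigma_I$, by (\ref{dist}).

\begin{theorem}\label{hyp}
Let $\tau$ be small enough. For $p\in\cP$, $0<\chi<\frac12\log(d/\delta)$ and $4\ell\le j\le N-4\ell$, we have
$$\nu_N^p\{r_j^p\ge-2\chi\ell\}=\E_N .$$
\end{theorem}
\begin{proof}
If both ends of the orbit stay away from $D$, the estimate is cohomological. Otherwise we cut off a bad end, which gains a factor, and start again.

Fix $m\in\{\ell,3\ell\}$ and $\chi<\chi'<\frac12\log(d/\delta)$, and shift time so that $j=0$. For $m\le b,b'\le m+2L^2$, let $f_{b,b'}$ be the minimum of $\log R^p$ over the windows in $[m,b]\times[m,b']$. Put
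$$\pi(b,b',z):=d^{-(b+b'+2L)}\ \nu^p_{[-b-L,\,b'+L]}\{f_{b,b'}\ge-z\}.$$
We claim that, for $b,b'\ge m+2L$ and $0\le z\le2\chi'\ell$,
\begin{equation}\label{rec}
\pi(b,b',z)\le\tfrac14\pi(b-2L,b',z+1)+\tfrac14\pi(b,b'-2L,z+1)+O(n^C/S).
\end{equation}

Consider first the part of the set $\{f_{b,b'}\ge-z\}$ where $\Sigma_{[-b-L,-b]}$ and $\Sigma_{[b',b'+L]}$ are both at most $\sqrt n$. Use the window $(b,b')$. By (\ref{dist}), on this part
$$\nu^p\le e^{C\sqrt n}(\omega^-)^{k-p}\wedge(\omega^+)^p\le e^{C\sqrt n+z}\,R^p\,(\omega^-)^{k-p}\wedge(\omega^+)^p .$$
Expand the last form into products of the $\omega_i$. In each product, either the steps in $[-\ell,\ell]$ have degree $p\pm1$, or the steps in $[-\ell,0]$ and those in $[0,\ell]$ have degrees differing by one. So at least $\ell$ steps have their degree outside $\cP$. By Lemma~\ref{mixed}, this part contributes at most $Cn^Ce^{C\sqrt n}e^{2\chi'\ell}\rho^\ell$, which is exponentially small.

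Consider next the part where $\Sigma_{[b',b'+L]}\ge\sqrt n$. We have $f_{b,b'-2L}\ge f_{b,b'}$. Apply Proposition~\ref{dec} to $f_{b,b'-2L}+z$, breaking the orbit at time $b'-L$. By Lemma~\ref{int}, the factor coming from the short piece is at most $CL^Cd^{2L}/\sqrt n$. We choose $\tau$ so small that $L^C/\sqrt n\to0$. This part then contributes at most $\frac14\pi(b,b'-2L,z+1)+O(n^C/S)$. The other end is treated by reversing time, and (\ref{rec}) follows.

Iterate (\ref{rec}) $L$ times, starting from $b=b'=m+2L^2$ and $z=2\chi\ell+2$. Since $\pi\le Cn^C$ always, we get $\pi(b,b',z)=O(n^C/S)$ for these initial values. Two applications of Proposition~\ref{dec} with $\theta=0$, one at each end, carry this estimate over to orbits of length $N$.
\end{proof}

We now explain what the smallness of $r_j^p$ means. Say that the sequence $(\omega_i)$ {\it has index $p$ at $j$} if, for the fixed window $(3\ell,3\ell)$ at $j$, we have $K^p\le1$ and $K^q\ge e$ for all $q\ne p$.

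\begin{lemma}\label{lin}
Let $0<\chi<\chi_1$, and let $n$ be large.

{\rm(a)} If $r_i^p\le-2\chi_1\ell$ whenever $|i-j|\le4\ell$, then $(\omega_i)$ has index $p$ at $j$.

{\rm(b)} Suppose that $\omega_{i+n}=B^*\omega_i$ for all $i\in\Z$, where $B$ is a linear automorphism, and that $\min_{p\in\cP}r_j^p\le-2\chi_1\ell$ for all $j$. Then for some $p\in\cP$ the map $B$ has $p$ eigenvalues of modulus at least $e^{\chi n}$ and $k-p$ eigenvalues of modulus at most $e^{-\chi n}$. Moreover, $(\omega_i)$ has index $p$ at every $j$.
\end{lemma}
\begin{proof}
Let $\lambda_1\ge\cdots\ge\lambda_k$ be the eigenvalues of $\omega^+$ with respect to $\omega^-$. Then
\begin{equation}\label{eig}
(\omega^-)^{k-q}\wedge(\omega^+)^q\asymp\lambda_1\cdots\lambda_q\,(\omega^-)^k,\qquad K^p\asymp\lambda_{p+1}+\lambda_p^{-1},
\end{equation}
where undefined terms are omitted. Taking the trace of $\omega_j$ with respect to $\omega^-+\omega^+$ gives $\omega_j\le kR^p(\omega^-+\omega^+)$. Let $|v|_i$ be the norm of a vector $v$ for $\omega_i$. Using a window with $m=\ell$, we see that $r_j^p\le-2\chi_1\ell$ implies the following {\it flaring} property at $j$ (the term is borrowed from \cite{BF}):
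\begin{center}
for each $v$, there is $i$ with $|i-j|\le\ell'$ and $|v|_i\ge e^{\chi\ell'}|v|_j$.
\end{center}

We use it in the following way. Let $v\ne0$ and $-\infty\le i_0\le j-4\ell$. Suppose that the maximum of $|v|_i$ on $[i_0,j+\ell]$ is attained at a flaring time which is at least $i_0+\ell'$. The larger value provided by flaring is then taken in $(j+\ell,j+\ell+\ell']$. Hence
\begin{equation}\label{cone}
\omega^+(v)\ge n^{-1}e^{2\chi\ell}\omega^-(v)\quad\mbox{for every window at $j$ with }b,b'\ge3\ell .
\end{equation}

(a) At time $j-3\ell$ there is a window $(b,b')$, with $b,b'\ge3\ell$, for which $R^p\le e^{-2\chi_1\ell}$. By (\ref{eig}), for this window $\omega^+(v)>n\,\omega^-(v)$ for all $v\ne0$ in some subspace of dimension $p$. Put $i_0:=j-3\ell-b$. For such a vector, the maximum of $|v|_i$ on $[i_0,j+\ell]$ is attained after time $j-4\ell$. So (\ref{cone}) holds on this subspace. In the same way, using the time $j+3\ell$, we get the inequality with $\omega^+$ and $\omega^-$ exchanged on a subspace of dimension $k-p$. We conclude by the min-max principle and (\ref{eig}).

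(b) Let $v$ be an eigenvector whose eigenvalue has modulus $e^{nz}$. The sequence $e^{-iz}|v|_i$, $i\in\Z$, is periodic. Flaring at a time where it is maximal gives $|z|\ge\chi$. For $v$ in the unstable space of $B$, the norm $|v|_i$ tends to 0 as $i\to-\infty$. So (\ref{cone}) holds with $i_0=-\infty$. The symmetric inequality holds on the stable space. Hence the sequence has index $p$ at every $j$, where $p$ is the dimension of the unstable space. By hypothesis, some window with $b,b'\ge3\ell$ has $K^q\le e^{-2\chi_1\ell}$ with $q\in\cP$. This forces $p=q$.
\end{proof}

\section{Distribution of periodic orbits}

A {\it periodic orbit of period $n$} is an orbit $(y_1,\ldots,y_n)\in Y_1^n$ with $x_n=x_0$. Its starting time is marked, and $n$ need not be its least period. If it is isolated among such orbits, its {\it multiplicity} is the local degree of the map
$$\Phi:=\big(x_0(y_{i+1})-x_1(y_i)\big)_{i\in\Z/n\Z},$$
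defined on $Y_1^n$ in local charts. For a map $F$, these are the usual notions. The {\it multipliers} of a regular periodic orbit are the eigenvalues of the derivative of $x_n\circ x_0^{-1}$.

Fix $0<\chi<\frac12\log(d/\delta)$. Let $\Per_{n,p}$ be the set of regular periodic orbits of period $n$ which have $p$ multipliers of modulus at least $e^{\chi n}$ and $k-p$ multipliers of modulus at most $e^{-\chi n}$. These orbits are isolated and have multiplicity one.

\begin{theorem}\label{main}
Let $F$ be a holomorphic correspondence with finite projections on a compact K\"ahler manifold $X$, satisfying {\rm(H)}. There is $\tau>0$ with the following properties.

{\rm(1)} For each $p\in\cP$,
$$\#\Per_{n,p}=\Tr\big((F^*)^n\,|\,H^{p,p}(X)\big)+O(d^ne^{-n^\tau/2}).$$

{\rm(2)} The isolated periodic orbits of period $n$ outside $\bigcup_{p\in\cP}\Per_{n,p}$ have total multiplicity $O(d^ne^{-n^\tau/2})$.

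{\rm(3)} For each $p\in\cP$ we have $1\in Z_p$, and there are complex measures $\mu_{p,\zeta}$, $\zeta\in Z_p$, such that for every smooth function $\varphi$
$$d^{-n}\sum_{o\in\Per_{n,p}}\varphi(x_0(o))=\sum_{\zeta\in Z_p}\zeta^n\int\varphi\,\d\mu_{p,\zeta}+O\big(e^{-n^\tau/2}\|\varphi\|_{{\cal C}^2}\big).$$
The measure $\mu_{p,1}$ is positive and non-zero, and $|\mu_{p,\zeta}|\le\mu_{p,1}$. Every quasi-p.s.h.\ function is $\mu_{p,1}$-integrable. In particular, no proper analytic subset of $X$ contains all these orbits.
\end{theorem}

The action on cohomology is called {\it simple} if $\cP=\{p\}$, $Z_p=\{1\}$ and $\Pi$ has rank one. In that case the normalized currents $(F^m)^*\omega^p$ and $(F^m)_*\omega^{k-p}$ converge to the Green currents \cite{DNV,LV1}, and we obtain the statement expected in \cite{DS2}.

\begin{corollary}\label{simple}
Assume that the action of $F$ on cohomology is simple. Then the measures $(F^m)_*\omega^{k-p}\wedge(F^m)^*\omega^p$, normalized to have mass one, converge to a probability measure $\mu$. There are $d^n(1+o(1))$ isolated periodic orbits of period $n$, counted with or without multiplicity. All but $o(d^n)$ of them belong to $\Per_{n,p}$, and they are equidistributed with respect to $\mu$.
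\end{corollary}

For the proof, take $N=n$ and $a=\lfloor n/2\rfloor$, and consider the set
$$T:=\{h_1<\eps^2,\ h_2<\eps^2\}\subset W$$
of cycles with two small jumps. We will count periodic orbits by integrating $\alpha_{\eps,1}\wedge\alpha_{\eps,2}$, which is supported in $T$.

Fix $\chi<\chi_1<\chi_2<\frac12\log(d/\delta)$. Put $I_1:=[L,n-L]$, let $\sigma_1$ be the closing map for this interval, and define a tame function on $I_1$ by
$$f_1:=2\chi_2\ell+\max_{|j-a|\le n/4+1}\ \min_{p\in\cP}r_j^p .$$
Define $I_2,\sigma_2,f_2$ in the same way after exchanging the factors of $W$. Every time in $\Z/n\Z$ occurs as a time $j$ in $f_1$ or in $f_2$. A point of $T$ is {\it good} if $\Sigma_{I_e}\le S$ and $f_e\circ\sigma_e<0$ for $e=1,2$. Let $T_{\rm bad}$ be the set of the other points of $T$.

\begin{lemma}\label{bad}
We have $\int_{T_{\rm bad}}(\beta_1+\beta_2)^{2k}=\E_n$.
\end{lemma}
\begin{proof}
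Consider first the term $\beta_1^k\wedge\beta_2^k$. By symmetry, it is enough to treat the conditions with $e=1$. The function
$$g:=\max(-\Sigma_{I_1},1-S)-\max(-\Sigma_{I_1},-S)$$
takes values in $[0,1]$. It equals 1 where $\Sigma_{I_1}\ge S$ and vanishes where $\Sigma_{I_1}\le S-1$. Open the second junction by Lemma~\ref{open}, and apply Lemma~\ref{int}. We find that $\{\Sigma_{I_1}>S\}$ has negligible measure.

Next, the function
$$\psi:=-\frac{\Sigma_{I_1}}{2S}-\frac12\log\Big(1+\frac{h_1}{\eps^2}\Big)$$
is $(\Theta_{I_1}+\beta_1)$-p.s.h. It is at least $-1$ on $T\cap\{\Sigma_{I_1}\le S\}$, and $\sigma_1$ is defined on $\{\psi>-2\}$. By the first assertion of Lemma~\ref{close}, we can apply Lemma~\ref{cut} to $f_1\circ\sigma_1$. Let $g$ now denote the function so obtained. Open the second junction, discard $\{\Sigma_{[0,n]}>S\}$ by Lemma~\ref{int}, and close the first junction by Lemma~\ref{close}. This gives
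$$\int g\,\beta_1^k\wedge\beta_2^k\le C\int g\,\beta_1^k\wedge\Omega_2^k+\E_n\le C\sum_q\nu_n^q\{f_1>-1\}+\E_n .$$
The terms with $q\in\cP$ are negligible by Theorem~\ref{hyp}, and the others by Lemma~\ref{mixed}.

It remains, by symmetry, to bound $\int_T\beta_1^{k+m}\wedge\beta_2^{k-m}$ for $1\le m\le k$. The function $v:=-u_{\eps,2}/s$ takes values in $[0,1]$ and is at least $1/2$ on $T$. Put
$$J_m:=\int_Wv^m\,\beta_1^{k+m}\wedge\beta_2^{k-m}.$$
Lemma~\ref{rule} gives $J_1=\E_n$. For $m\ge2$ we have $\ddc v^m\ge-ms^{-1}v^{m-1}\beta_2$. Using Lemma~\ref{ker}(b) and the sign of $V_{k+m}$, we get
$$J_m\le\frac Cs\int|u_{\eps,2}|\,\Omega_1^{k+m}\wedge\beta_2^{k-m}+CJ_{m-1}.$$
The first term is negligible by Lemma~\ref{int}. So all the $J_m$ are negligible.
\end{proof}

\begin{lemma}\label{newton}
There are a finite set ${\cal O}\subset\bigcup_{p\in\cP}\Per_{n,p}$ and disjoint sets $T_o$, $o\in{\cal O}$, open and closed in $T$, which cover the good points and have the following properties.

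{\rm(a)} The orbit $o$ is the only periodic orbit in $T_o$, and each $x_i$ varies by at most $\sqrt\eps$ on $T_o$.

{\rm(b)} If $o\in\Per_{n,p}$, then everywhere on $T_o$ we have $\Sigma_{I_1}\le2S$, and the first piece has index $p$ at time $j_0:=\lfloor a/2\rfloor$.

{\rm(c)} $\int_{T_o}\alpha_{\eps,1}\wedge\alpha_{\eps,2}=1$.
\end{lemma}
\begin{proof}
Let $y$ be a good point. Choose charts of $X$ near $x_0(y)$ and $x_a(y)$, and use $(z,z'):=(x_0,x_a')$ as coordinates on $W$. Write $x_a=\phi(z)$ and $x_n'=\phi'(z')$, and put
$$H(z,z'):=\big(z'-\phi(z),\ z-\phi'(z')\big).$$
By (L), these maps are defined on the ball $\mathbb B$ of centre $y$ and radius $\sqrt\eps$, and their first two derivatives are bounded there by $e^{CS}$.

At a point of $\mathbb B$, put $B:=D\phi'(z')D\phi(z)$. On the tangent space of the variable $z$, take the metrics $\omega_i$ for $0\le i\le a$ and $D\phi(z)^*\omega_i'$ for $a<i<n$. Extend this sequence by $\omega_{i+n}=B^*\omega_i$. By (L), on $I_e$ it agrees up to a factor 2, after a linear identification, with the sequence of metrics of the orbit $\sigma_e(y)$. Such a change modifies each $r_j^p$ by at most $2k\log2$. So Lemma~\ref{lin}(b) applies at every point of $\mathbb B$. The integer $p$ which it gives is constant on $\mathbb B$, by continuity of the eigenvalues.

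In particular $|\det DH|=|\det({\rm id}-B)|\ge2^{-k}$, so $\|(DH)^{-1}\|\le e^{CS}$. By the inverse function theorem, $H$ is injective on $\mathbb B$ and shrinks distances by a factor at most $e^{CS}$. Its image contains the ball of radius $e^{-CS}\sqrt\eps$ about $H(y)$. Since $H(y)=O(\eps)$, the map $H$ has a unique zero $o$ in $\mathbb B$, and $o\in\Per_{n,p}$.

The set $T_o:=T\cap\mathbb B$ lies within distance $e^{CS}\eps$ of $y$ and of $o$. So it is open and closed in $T$, and it depends only on $o$. If two such sets meet, the two zeros lie in the same ball, hence coincide. The orbits $o$ are isolated points of a compact analytic set, so they are finite in number. This proves (a) and (b).

The set $\{h<\eps^2\}$ is a tubular neighbourhood of $\Delta$. The form $\alpha_\eps$ has compact support in it and represents the non-zero class $\{\Delta\}$ on $X\times X$. Hence it represents the Thom class. So the integral in (c) is the intersection number of $\mathbb B$ with $\Delta\times\Delta$, which is 1.
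\end{proof}

Put $T':=T\setminus\bigcup T_o$. This set is open and closed in $T$, and it is contained in $T_{\rm bad}$.

\begin{lemma}\label{upper}
The isolated periodic orbits of period $n$ outside ${\cal O}$ have total multiplicity $\E_n$.
\end{lemma}
\begin{proof}
The preimages in $W$ of such an orbit lie in $T'$. They are isolated zeros of the local map $H=(t_1,t_2)$ given by the two jumps. The sum of the local degrees of $H$ at these points is the multiplicity of the orbit. To see this, take a generic small value of $H$. Its preimages are regular broken orbits at which $H$, and therefore $\Phi$, is locally invertible. They form a fibre of $\Phi$.

Take a smooth convex function $\phi$ on $\R$ such that $\phi(z)=z$ for $z\ge0$, and $\phi(z)=c_0+c_1e^{2z}$ near $-\infty$, with $c_1>0$. For $0<\eta\le\eps/2$, put
$$B_\eta:=A(\Omega_1+\Omega_2)+\ddc\phi\Big(\frac12\log\frac{h_1+h_2}{\eta^2}\Big).$$
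This form is smooth and positive. Up to additive constants, the potentials agree outside the compact set $T'\cap\{h_1+h_2\le\eps^2/4\}$. By Stokes' formula, $\int_{T'}B_\eta^{2k}$ does not depend on $\eta$.

On the tube $\{h<\eps^2\}$, the function $h/\eps^2$ has bounded derivatives in the coordinates $(x,t/\eps)$. So $B_{\eps/2}\le C(\beta_1+\beta_2)$ on $T$, and the integral is negligible by Lemma~\ref{bad}.

On the other hand, with the notation of the proof of Lemma~\ref{ker}, near $\Delta$ we have
$$\ddc h=h\,(2\hat\beta+4\,\d u\wedge\dc u)-2Ah\Omega\ \ge\ C^{-1}\ddc|t|^2-2Ah\Omega .$$
Hence $B_\eta\ge C^{-1}\eta^{-2}\ddc|H|^2$ where $|H|\le\eta/C$, if $C$ is large. For $\eta$ small enough, each isolated zero of $H$ therefore contributes to the integral at least a fixed positive constant times its local degree.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{main}.}
Lemma~\ref{upper} proves (2). It also shows that $\Per_{n,p}\setminus{\cal O}$ has negligible cardinality.

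Fix $p\in\cP$ and a smooth function $\varphi$ with $0\le\varphi\le1$ and $\|\varphi\|_{{\cal C}^2}\le1$. Put $I:=[j_0-3\ell,j_0+3\ell]$. Apply Lemma~\ref{cut} with $\psi=-\Sigma_I/(2S)$ and $f=-\log K^p$, where $K^p$ is computed for the window $(3\ell,3\ell)$ at $j_0$. Let $g_p$ be the function obtained, and put $g:=\min(g_p,\varphi(x_{j_0}))$. By Lemma~\ref{newton}(b), on $T_o$ the function $g$ equals $\varphi(x_{j_0})$ if $o\in\Per_{n,p}$, and it vanishes otherwise. The set $\Per_{n,p}$ is invariant under the shift of time. So Lemmas \ref{bad} and \ref{newton} give
$$\sum_{o\in\Per_{n,p}}\varphi(x_0(o))=\int_Wg\,\alpha_{\eps,1}\wedge\alpha_{\eps,2}+\E_n=\int_Wg\,\alpha_1\wedge\alpha_2+\E_n .$$
The last equality comes from (\ref{max}) and Lemma~\ref{open}, applied to each junction in turn.

Write the K\"unneth decomposition $\alpha=\sum\pm\,\xi_i(x)\wedge\xi_i^\vee(x')$, where $(\xi_i)$ is a basis of harmonic forms of pure bidegree and $(\xi_i^\vee)$ is the dual basis. The last integral is a sum of terms
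$$\pm\int_{Y_a}g\ x_0^*\xi_j^\vee\wedge x_a^*\xi_i\ \cdot\int_{Y_{n-a}}x_0^*\xi_i^\vee\wedge x_{n-a}^*\xi_j ,$$
in which $\xi_i$ and $\xi_j$ have the same bidegree $(q,q')$. As in \cite{D2}, the Cauchy--Schwarz inequality bounds the integrands pointwise by $C(\nu^q\nu^{q'})^{1/2}$. By Lemma~\ref{mixed}, the term is negligible unless both $q$ and $q'$ are in $\cP$. If they are, and if $q<q'$ for instance, then $q+1$ and $q'-1$ are not in $\cP$. In this case (\ref{eig}), applied to the metrics at the two ends, gives $\nu^q\nu^{q'}\le C\nu^{q+1}\nu^{q'-1}$. So the term is again negligible.

There remain the terms with $q=q'\in\cP$. By Theorem~\ref{hyp} and Lemmas \ref{lin}(a) and \ref{int}, outside a set of $\nu_a^q$-measure $\E_a$ the orbit has index $q$ at $j_0$ and satisfies $\Sigma_I\le S$. We may thus replace $g$ by $0$ if $q\ne p$, and by $\varphi(x_{j_0})$ if $q=p$. Summing over $i$ and $j$, we obtain
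$$d^{-n}\sum_{o\in\Per_{n,p}}\varphi(x_0(o))=\Tr\big(M_a(\varphi)P^{n-a}\big)+O(n^C/S).$$
By linearity this holds for every smooth $\varphi$, with the error multiplied by $\|\varphi\|_{{\cal C}^2}$. Since $M_a(1)=P^a$, we get (1).

Let $\mu_n$ be the measure defined by the left side. By (1), its mass is bounded. By Proposition~\ref{trace}, $\mu_n(\varphi)$ equals $\sum_\zeta\zeta^nQ_\zeta(n)$ up to the error stated in (3), where the $Q_\zeta$ are polynomials. Such a sum is bounded only if all the $Q_\zeta$ are constant. Hence $Q_\zeta=\Tr(M(\varphi)\Pi_\zeta)$, and we call this number $\mu_{p,\zeta}(\varphi)$.

The functional $\mu_{p,\zeta}$ is the Ces\`aro limit of $\zeta^{-n}\mu_n$. So it is a measure, dominated by the Ces\`aro limit of $\mu_n$. Its total mass is the rank of $\Pi_\zeta$, so the latter limit is not zero. Therefore $1\in Z_p$, and this limit is $\mu_{p,1}$. Finally, Proposition~\ref{trace} gives $|\mu_{p,1}(\varphi)|\le C(1+\|\varphi\|_{L^1})$ for smooth $\omega$-p.s.h.\ functions. Every $\omega$-p.s.h.\ function is a decreasing limit of smooth ones \cite{BK}, so it is $\mu_{p,1}$-integrable. This proves (3).
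\hfill$\square$

\medskip
\noindent{\bf Proof of Corollary \ref{simple}.}
Put $\mu:=\mu_{p,1}$. The last assertion of Proposition~\ref{trace}, applied to the classes of $\omega^{k-p}$ and $\omega^p$, shows that $d^{-2m}(F^m)_*\omega^{k-p}\wedge(F^m)^*\omega^p$ tends to $\big(\{\omega\}^{k-p}\smile\Pi\{\omega\}^p\big)\,\mu$. The constant is positive, because $\|P^m\|\le C\,\{\omega\}^{k-p}\smile P^m\{\omega\}^p$. The other assertions follow from Theorem~\ref{main}.
\hfill$\square$

\section{Algebraic recurrences and words in automorphisms}

We apply the preceding results to two families of correspondences on surfaces. In both, the dominant degree is $d_1$.

\begin{corollary}
Let $Q(z_0,z_1,z_2)$ be a generic polynomial of partial degrees $(a,b,c)$, with $a,c\ge2$ and $b>|a-c|$. Put $\lambda:=\frac12(b+\sqrt{b^2+4ac})$. Then the recurrence $Q(z_{i-1},z_i,z_{i+1})=0$ has $\lambda^n(1+o(1))$ isolated solutions of period $n$ with values in $\P^1$. Almost all of them are saddles, and the pairs $(z_0,z_1)$ are equidistributed with respect to a probability measure on $\P^1\times\P^1$.
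\end{corollary}
\begin{proof}
Consider the correspondence $(z_0,z_1)\mapsto(z_1,z_2)$ on $\P^1\times\P^1$. The $c+1\ge3$ coefficients of $Q$ with respect to $z_2$ have no common zero, and the same holds for $z_0$. So both projections are finite. We have $d_0=c$ and $d_2=a$. If $e_1,e_2$ are the classes of the fibres, then $F^*e_1=ce_2$ and $F^*e_2=ae_1+be_2$. The eigenvalues on $H^{1,1}$ are $\lambda$ and $-ac/\lambda$. The condition $b>|a-c|$ is equivalent to $\lambda>\max(a,c)$. So Corollary~\ref{simple} applies.
\end{proof}

\begin{corollary}
Let $X\subset(\P^1)^3$ be a generic surface of degree $(2,2,2)$, and let $\iota_1,\iota_2,\iota_3$ be its three covering involutions. The $3^n$ words of length $n$ in the $\iota_j$ have, all together, $5^n(1+o(1))$ isolated fixed points. Almost all of them are saddles, and they are equidistributed with respect to a probability measure on $X$.
\end{corollary}
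\begin{proof}
Let $F$ be the sum of the three graphs, so that $d_0=d_2=3$. The classes $e_j$ of the fibres satisfy $F^*e_1=e_1+2e_2+2e_3$, and the symmetric relations. On their span, the eigenvalues are $5,-1,-1$. Each $\iota_j$ acts by $-1$ on the orthogonal complement. So the action is simple, with $d=5$.
\end{proof}

We end with examples showing that the generality of Theorem~\ref{main} is needed, and that (H) cannot be dropped.

\begin{examples}\rm
Let $f$ be an endomorphism of $\P^k$ of algebraic degree $m\ge2$, with $k\ge2$. Let $F$ be the sum of $f$ and $f^{-1}$, as in \cite{LV1}. Then $d_q=m^q+m^{k-q}$ and $\cP=\{0,k\}$. There are asymptotically $(m^k+1)^n$ repelling orbits of period $n$, and as many attracting ones. Yet for every even $n$, the graph of $F^n$ contains the diagonal.

Let $X$ be the square of an elliptic curve. Let $F$ be the sum of the two correspondences $\{2x'=A_jx\}$, where
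$$A_1=\begin{pmatrix}4&1\\0&1\end{pmatrix},\qquad A_2=\begin{pmatrix}1&0\\0&4\end{pmatrix}.$$
Then $d_0=d_2=32$. Identify $H^{1,1}$ with the Hermitian matrices. Then $F^*$ is the map $G\mapsto4\sum{}^tA_jGA_j$. Its eigenvalues are $68,68,32,32$, and it has a Jordan block at $68$. The volume of the graph of $F^n$ has order $n\,68^n$, whereas the number of isolated periodic orbits is asymptotic to $2\cdot68^n$.

Finally, the product of any correspondence with the identity of $\P^1$ has two consecutive maximal degrees, and it has no isolated periodic orbit.
\end{examples}

\end{document}
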